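# Zimmer's conjecture for area-preserving homeomorphisms of surfaces: SL(n,ℤ), n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every action of a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\ge4$, or of $\mathrm{Sp}_{2g}(\mathbb Z)$, $g\ge2$, by area-preserving homeomorphisms of a compact surface has finite image. No differentiability is assumed. More generally, in any action of these groups by homeomorphisms of a compact surface, one finite-index subgroup fixes the support of every invariant probability measure. We also prove that every ergodic invariant probability measure of a Kazhdan group of orientation-preserving homeomorphisms of the sphere has discrete spectrum.

## 1. Introduction

Zimmer's conjecture predicts that a higher-rank lattice acting on a compact surface and preserving area acts through a finite group.

### Previous results

For diffeomorphisms this is known.

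- Polterovich [Po] treated smooth actions of non-uniform lattices in positive genus.
- Franks and Handel [FH] treated $C^1$ actions of finite-index subgroups of $\mathrm{SL}_n(\mathbb Z)$, $n\geq3$, on all closed oriented surfaces.
- Brown, Fisher and Hurtado [BFH] proved far-reaching differentiable results in all dimensions.
- For Kazhdan groups, Zimmer [Z3] proved that smooth area-preserving actions on closed surfaces have discrete spectrum. Lee and Miller [LM] recently proved that $C^9$ area-preserving actions have finite image.

For homeomorphisms, the case of the circle is due to Witte [Wi] and Deroin–Hurtado [DH]. In higher dimension there are theorems for the full group $\mathrm{SL}_n(\mathbb Z)$, such as that of Bridson–Vogtmann [BV], whose proof uses torsion. They say nothing about torsion-free subgroups of finite index; see Ye's survey [Ye, §3]. Wang [Wa] extended the symplectic action function to certain surface homeomorphisms, but his application to Zimmer's conjecture is in class $C^1$. To my knowledge, the conjecture for area-preserving homeomorphisms was open for every torsion-free higher-rank lattice, even on the disc.

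### New results

Surfaces are connected. They may be non-orientable or have boundary unless stated otherwise.

**Theorem A.** *Let $\Gamma$ be a finite-index subgroup of $\mathrm{SL}_n(\mathbb Z)$, $n\ge4$, or of $\mathrm{Sp}_{2g}(\mathbb Z)$, $g\ge 2$. For every action of $\Gamma$ by homeomorphisms of a compact surface, there is a finite-index subgroup that fixes pointwise the support of every $\Gamma$-invariant probability measure.*

*In particular, an action that preserves area, or any probability measure of full support, has finite image.*

*The same holds for every irreducible lattice that contains a copy of a finite-index subgroup of $\mathrm{Sp}_4(\mathbb Z)$, in a connected semisimple Lie group of real rank at least two with finite centre and no compact factors.*

The theorem also applies to the plane, by one-point compactification.

An invariant probability measure $\mu$ has *discrete spectrum* if finite-dimensional invariant subspaces span a dense subspace of $L^2(\mu)$.

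**Theorem B.** *Let a countable group with property (T) act on a closed orientable surface by homeomorphisms isotopic to the identity. Then every ergodic invariant probability measure has discrete spectrum.*

Theorem A does not cover finite-index subgroups of $\mathrm{SL}_3(\mathbb Z)$, for which we obtain only Theorem B. The topological Zimmer conjecture without an invariant measure also remains open.

### Method

We start from the viewpoint of Bavard's paper on the ray graph [Ba], which follows Calegari [Ca]. A group of planar homeomorphisms with an invariant compact set is studied through homotopy classes of rays that leave a marked fixed point and run in the complement of that set. The rays are straightened to geodesics in the universal cover and recorded on the circle at infinity. No derivatives are needed. We use this passage to the circle at infinity, but not the hyperbolicity of the ray graph.

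In our setting the compact set is the fixed set of a unipotent element, and there is no marked point. The main step is to construct a measurable substitute for one.

1. A sign asymmetry on configurations of five points gives Theorem B (§3). This is in the spirit of the orientation argument by which [Ba] shows that an axis cannot be reversed.
2. Relative property (T), applied to homotopy classes of paths, then produces a *measurable base point* (§4).
3. A base point lifts a Heisenberg subgroup to the universal cover, compactified by its circle at infinity. On this closed disc a linking cocycle is bounded on each generator. This replaces the derivative bound in the distortion argument of [FH], and leads to a contradiction with a theorem of Le Calvez (§§5–6).

## 2. Results used

Acting groups are countable, and measurable statements are understood modulo null sets. The group $\mathrm{Homeo}^+(S^2)$ is path-connected and has finite fundamental group. Write $\mathbb D$ for the open unit disc. The group $\mathrm{Homeo}^+(\overline{\mathbb D})$ is path-connected, and so is the stabilizer of a boundary point.

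**(F1)** Over an ergodic probability-preserving action of a Kazhdan group, every measurable cocycle with values in $\mathbb R^d$ or $\mathrm{PSL}_2(\mathbb R)$ is cohomologous to one with values in a compact subgroup. No integrability is required. See [Z1, Theorem 9.1.1] and [Z2].

**(F2)** For a Kazhdan group acting on a compact metrizable space, the ergodic invariant probability measures form a weak-∗ closed set [GW].

**(F3)** In the lattices of Theorem A, every infinite normal subgroup has finite index (Margulis; see [Z1, Theorem 8.1.2]). A torsion-free finite-index subgroup of $\mathrm{Sp}_4(\mathbb Z)$ has property (T). Its non-atomic ergodic probability-preserving actions are essentially free [SZ]. Its homomorphisms to mapping class groups of closed orientable surfaces with finitely many marked points have finite image [FM].

**(F4)** An orientation-preserving homeomorphism of the plane that preserves a nonzero finite measure has a fixed point. This follows from Poincaré recurrence and Brouwer's theorem; see [Fr].

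**(F5)** (Le Calvez [LC].) Let $f$ be an orientation-preserving homeomorphism of the plane, and let $v$ be a periodic point that is not fixed. There is a fixed point $p$ such that the rotation number of $v$ in the annulus $\mathbb R^2\setminus\{p\}$ is nonzero in $\mathbb R/\mathbb Z$.

If $f^k(v)=v$, this rotation number is $1/k$ times the winding number of the loop $f_t(v)-f_t(p)$. Here $(f_t)_{0\le t\le k}$ is the $k$-fold concatenation of an isotopy from the identity to $f$. The winding number is the class of a loop in the configuration space of two points, so it may equally be computed in the model $\mathbb D$ of the plane.

**(F6)** Let $W\subset S^2$ be a domain of one of the following two types:

- $\pi_1(W)$ is non-abelian;
- $W$ is simply connected and its complement has more than one point.

Then $\widetilde W$ can be identified with $\mathbb D$ so that, for each homeomorphism $h$ of $S^2$ preserving $W$, every lift of $h|_W$ extends to a homeomorphism of $\overline{\mathbb D}$. In the first case use a complete hyperbolic metric without half-planes and [CC, Theorem 3.1]. In the second use prime ends [Ma].

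### The Jacobi group

Let $J<\mathrm{Sp}_4(\mathbb Z)$ be the stabilizer of the first basis vector $e$. Let $N\lhd J$ be the kernel of its action on $e^\perp/\mathbb Ze$, and let $Z\cong\mathbb Z$ be the group of integral transvections along $e$. Then $N$ is a lattice in the three-dimensional Heisenberg group, $Z$ is central in $J$, and $[N,N]$ has finite index in $Z$. Moreover,
$$(J/Z,\;N/Z)\cong(\mathbb Z^2\rtimes \mathrm{SL}_2(\mathbb Z),\;\mathbb Z^2).$$

An element $a$ of a finitely generated group is called *distorted* if $\liminf |a^n|/n=0$, where $|\cdot|$ is word length.

**Lemma 2.1.**

(a) *If $H<J$ has finite index, then $(H,H\cap N)$ has relative property (T).*

(b) *If $N'<N$ has finite index, then $1\ne[N',N']\subset Z$, and every element of $Z\cap N'$ is distorted in $N'$.*

*Proof.* (a) The pair $(J/Z,N/Z)$ has relative property (T) [BHV, §4.2]. Since $Z/[N,N]$ is finite, so does $(J/[N,N],N/[N,N])$. For a nilpotent normal subgroup, relative property (T) for the abelianization implies it for the subgroup [CMS, Theorem 1.2]. Thus $(J,N)$ has relative property (T). Inducing representations from $H$ to $J$ gives (a).

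(b) Choose $x,y\in N'$ that are independent in $N/Z$. Then $c=[x,y]\neq1$ and $c^{n^2}=[x^n,y^n]$. Every element of $Z$ has a positive power in $\langle c\rangle$. ∎

## 3. Discrete spectrum on the sphere

Until Corollary 3.3, let $\Gamma$ be any Kazhdan group acting on $X=S^2=\widehat{\mathbb C}$ by orientation-preserving homeomorphisms. Let $C_5\subset X^5$ be the set of tuples of distinct points, and let $\tau$ exchange the first two coordinates. We use a cocycle on configuration space of the kind considered by Gambaudo and Ghys [GG].

**Lemma 3.1.** *No ergodic $\Gamma$-invariant probability measure on $C_5$ is $\tau$-invariant.*

*Proof.* Put
$$R(x)=\frac{(x_1-x_2)(x_3-x_4)(x_3-x_5)}{(x_1-x_3)(x_2-x_3)(x_4-x_5)}.$$
Each variable occurs equally often in the numerator and the denominator. Hence $R$ is Möbius invariant and extends to a continuous map $C_5\to\mathbb C^*$. Also
$$R\circ\tau=-R.$$

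For $g\in\Gamma$, choose an isotopy $(g_t)$ from the identity to $g$. Let $c(g,x)\in\mathbb R$ be the net change in the argument of $R(g_tx)$. A homomorphism from the finite group $\pi_1(\mathrm{Homeo}^+(S^2))$ to $\mathbb Z$ vanishes, so $c$ does not depend on the isotopy. Thus $c$ is a cocycle. It is continuous in $x$ and satisfies $c(g,\tau x)=c(g,x)$.

Suppose that $\lambda$ is ergodic and $\tau$-invariant. By (F1),
$$c(g,x)=\varphi(gx)-\varphi(x)$$
for a $\lambda$-measurable real function $\varphi$. Replacing $\varphi$ by $(\varphi+\varphi\circ\tau)/2$, we may assume that it is $\tau$-invariant.

The function $u=e^{-i\varphi}R/|R|$ is then $\Gamma$-invariant, hence constant. But $|u|=1$ and $u\circ\tau=-u$, a contradiction. ∎

**Proposition 3.2.** *Every ergodic $\Gamma$-invariant probability measure $\mu$ on $X$ has discrete spectrum.*

*Proof.* Let $(Y,\nu)$ be the maximal factor of $(X,\mu)$ with discrete spectrum. By Mackey's description of such actions, $Y=K/L$ for a compact metrizable group $K$, and $\Gamma$ acts through a homomorphism to $K$ with dense image. Disintegrate $\mu=\int\mu_y\,d\nu(y)$. For $\mathbf k=(k_1,\dots,k_5)\in K^5$, define a $\Gamma$-invariant probability measure on $X^5$ by
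$$\lambda_{\mathbf k}=\int_K\mu_{kk_1L}\times\dots\times\mu_{kk_5L}\,dk.$$

The orthogonal complement of $L^2(Y)$ in $L^2(X)$ has no nonzero finite-dimensional subrepresentation. Its tensor product with any unitary representation therefore has no nonzero invariant vector. Hence the $\Gamma$-invariant functions in $L^2(\mu^5)$ are exactly the $K$-invariant functions on $Y^5$. It follows that the $\lambda_{\mathbf k}$ form the ergodic decomposition of $\mu^5$. In particular, almost every $\lambda_{\mathbf k}$ is ergodic.

The map $\mathbf k\mapsto\lambda_{\mathbf k}$ is weak-∗ continuous. Indeed, given $f_1,\dots,f_5\in C(X)$, put $F_j(k)=\int f_j\,d\mu_{kL}$. Then
$$\int f_1\otimes\dots\otimes f_5\,d\lambda_{\mathbf k}=\int_K\prod_jF_j(kk_j)\,dk.$$
This is continuous in $\mathbf k$, because the $F_j$ are bounded and translation is continuous in $L^1(K)$.

By (F2), every $\lambda_{\mathbf k}$ is ergodic. In particular, the permutation-invariant measure
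$$\lambda=\int_Y\mu_y^{\,5}\,d\nu(y)$$
is ergodic. So $\lambda\{x_1=x_2\}$ is $0$ or $1$. If it were $0$, then $\lambda$ would be carried by $C_5$, contradicting Lemma 3.1. Hence it is $1$, and almost every $\mu_y$ is a point mass. Thus $X\to Y$ is a measurable isomorphism. ∎

Call an invariant probability measure *profinite* if there is a refining sequence of finite measurable partitions $\mathcal P_i$, each permuted by the group, that generates the $\sigma$-algebra. Ergodicity is not required. This property passes to subgroups and to normalized restrictions to invariant sets of positive measure.

**Corollary 3.3.** *If $\Gamma$ has finite index in $\mathrm{Sp}_4(\mathbb Z)$, then every ergodic $\Gamma$-invariant probability measure on $X$ is profinite.*

*Proof.* Let $\rho$ be a finite-dimensional unitary representation of $\Gamma$. The closure of $\rho(\Gamma\cap N)$ is a compact nilpotent Lie group, so it is virtually abelian. By Lemma 2.1(b), $\ker\rho$ is infinite. By (F3), it has finite index.

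Let $\Gamma_i$ be the intersection of all subgroups of $\Gamma$ of index at most $i$. The finite group $\Gamma/\Gamma_i$ acts ergodically on the $\sigma$-algebra of $\Gamma_i$-invariant sets. That $\sigma$-algebra is therefore generated by a finite partition $\mathcal P_i$. These partitions generate the whole $\sigma$-algebra, by Proposition 3.2 and the preceding paragraph. ∎

## 4. Measurable base points

Let a group $M$ act by homeomorphisms on a surface $W$, preserving a probability measure $\mu$. Let $\pi:\widetilde W\to W$ be the universal cover and $\Pi$ its deck group.

**Definition.** A *measurable base point* for $M$ is a quadruple $(M',\sigma,A,s)$ consisting of:

- a finite-index subgroup $M'<M$;
- an action $\sigma$ of $M'$ by homeomorphisms of $\widetilde W$ that lifts its action on $W$;
- an $M'$-invariant measurable set $A\subset W$ with $\mu(A)>0$;
- a measurable section $s:A\to\widetilde W$ of $\pi$ such that $s(gx)=\sigma(g)s(x)$ for $g\in M'$.

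The lifted action then preserves the nonzero finite measure $s_*(\mu|_A)$.

The next proof adapts Ioana's argument for cocycle superrigidity of profinite actions [Io]. We give it in full because our normal subgroup need not act ergodically.

**Lemma 4.1.** *Let $H$ act on $W$ by homeomorphisms, preserving a profinite probability measure $\mu$. Let $M\lhd H$, and suppose that $(H,M)$ has relative property (T). For every $B\subset W$ of positive measure, there is a measurable base point $(M',\sigma,A,s)$ for $M$ with $\mu(A\cap B)>0$.*

*Proof.* Fix $0<\varepsilon<\mu(B)/10$ and a Borel section $s_0:W\to\widetilde W$.

**Step 1: an almost invariant family of paths.** Let
$$\Omega=(\widetilde W\times\widetilde W)/\Pi.$$
This is the space of homotopy classes of paths in $W$ relative to their endpoints. It covers $W\times W$, and $H$ acts on it. Let $\xi$ be the indicator function of the section
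$$U=\{[s_0(x),s_0(x')]:x,x'\in W\}.$$

For $P\in\mathcal P_i$, let $\mu_P$ be the normalized restriction of $\mu$ to $P$. The probability measure
$$\lambda_i=\sum_{P\in\mathcal P_i}\mu(P)\,\mu_P\times\mu_P$$
is $H$-invariant. Lift it to a measure $\widetilde\lambda_i$ on $\Omega$, using counting measure on the fibres. Then $H$ acts unitarily on $L^2(\widetilde\lambda_i)$, and $\xi$ is a unit vector.

For $h\in H$, choose a lift $\tilde h$ and define $w_h:W\to\Pi$ by
$$\tilde h\,s_0(x)=w_h(x)\,s_0(hx).$$
The path $h[s_0(x),s_0(x')]$ lies in $U$ exactly when $w_h(x)=w_h(x')$. Therefore
$$\langle h\xi,\xi\rangle=\sum_{P\in\mathcal P_i}\mu(P)\sum_{d\in\Pi}\mu_P(w_h=d)^2=\sum_{d\in\Pi}\big\|\mathbb E(\mathbf 1_{\{w_h=d\}}\mid\mathcal P_i)\big\|_2^2.\tag{1}$$
By martingale convergence and Fatou's lemma, this tends to $\sum_d\mu(w_h=d)=1$.

Relative property (T) and the normality of $M$ give a finite set $Q\subset H$ and $\kappa>0$ with the following property. In any unitary representation of $H$, a vector $v$ is within $\kappa^{-1}\max_{h\in Q}\|hv-v\|$ of an $M$-invariant vector. Hence there are $M$-invariant vectors $\eta_i\in L^2(\widetilde\lambda_i)$ with $\|\eta_i-\xi\|\to0$.

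Write
$$\|\eta_i-\xi\|^2=\sum_P\mu(P)\,e_P,$$
where $e_P$ is the squared distance computed with the lift of $\mu_P\times\mu_P$. Call $P$ *good* if $e_P<\varepsilon/2$. Fix $i$ so large that the good cells have total measure greater than $1-\varepsilon$.

**Step 2: lifting the stabilizer of a good cell.** Let $P$ be good, and let $M_P$ be its stabilizer in $M$, which has finite index. Every $g\in M_P$ fixes the restriction of $\eta_i$ over $P\times P$. So it moves the restriction of $\xi$ by at most $2\sqrt{e_P}$. The computation in (1) gives
$$\sum_d\mu_P(w_g=d)^2\ge1-2e_P>1-\varepsilon.$$
Thus $w_g$ is constant on a set of $\mu_P$-measure greater than $1-\varepsilon$. Consequently there is a unique lift $\sigma(g)$ of $g$ with
$$\mu_P\{x:\sigma(g)s_0(x)=s_0(gx)\}>1-\varepsilon.\tag{2}$$
Since $3\varepsilon<1$, the lifts $\sigma(g)\sigma(g')$ and $\sigma(gg')$ agree at some point, so they are equal. Hence $\sigma$ is an action of $M_P$.

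**Step 3: an invariant section.** Lift $\mu_P$ to a measure $\widetilde\mu_P$ on $\widetilde W$, and let $v=\mathbf 1_{s_0(W)}\in L^2(\widetilde\mu_P)$. By (2), $\|\sigma(g)v-v\|^2<2\varepsilon$ for every $g\in M_P$.

Let $v'$ be the vector of least norm in the closed convex hull of the orbit of $v$. It is $\sigma(M_P)$-invariant and satisfies $\|v'-v\|^2\le2\varepsilon$. It is nonnegative and has sum at most $1$ on almost every fibre, since these conditions are closed and convex.

The invariant set $S=\{v'>1/2\}$ therefore meets almost every fibre at most once, and
$$\widetilde\mu_P(s_0(W)\setminus S)\le4\|v'-v\|^2\le8\varepsilon.$$
So $S$ is the image of an equivariant section over an $M_P$-invariant set $A_P\subset P$ with $\mu_P(A_P)\ge1-8\varepsilon$.

The sets $A_P$, for good $P$, cover all but measure $9\varepsilon<\mu(B)$ of $W$. One of them meets $B$ in positive measure. ∎

## 5. An obstruction on the closed disc

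**Lemma 5.1.** *Let a finitely generated group $G$ act on $\overline{\mathbb D}$ by orientation-preserving homeomorphisms. Let $f\in\mathrm{Homeo}^+(\overline{\mathbb D})$ commute with this action and fix a point $q\in\partial\mathbb D$. Let $a\in G$ be a distorted element that acts as $f^k$, with $k\ge1$.*

*Suppose that $G$ also acts by homeomorphisms on a simply connected surface $Y$, and that there is a continuous equivariant map*
$$j:Y\to\mathbb D\setminus\mathrm{Fix}(f).$$
*Then $a$ has no fixed point in $Y$.*

*Proof.* The set $F=\mathrm{Fix}(f)\subset\overline{\mathbb D}$ is compact and $G$-invariant. For $\mathbf p=(p,p')\in F^2$ and $y\in Y$, put
$$u(\mathbf p,y)=\frac{j(y)-p}{j(y)-p'}\in\mathbb C^*.$$

For $g\in G$, choose an isotopy $(g_t)$ of $\overline{\mathbb D}$ from the identity to $g$. Let $c(g;\mathbf p,y)$ be the net change in the argument of
$$\frac{g_tj(y)-g_tp}{g_tj(y)-g_tp'}.$$
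This does not depend on the isotopy. Indeed, along a loop $(h_t)$ of homeomorphisms, the winding number of $h_tv-h_tp$ is continuous on the connected space of pairs $v\ne p$. It is therefore constant, and cancels in the quotient. Thus $c$ is a continuous cocycle over the action on $F^2\times Y$.

Fix $y_0\in Y$. Let $\theta(\mathbf p,y)$ be the net change in the argument of $u(\mathbf p,\cdot)$ along a path from $y_0$ to $y$. It is well defined because $Y$ is simply connected, and it is jointly continuous. Define
$$b(g;\mathbf p,y)=c(g;\mathbf p,y)-\theta(g\mathbf p,gy)+\theta(\mathbf p,y).$$
This is again a continuous cocycle. By the definitions,
$$b(g;\mathbf p,y)\equiv\arg u(g\mathbf p,y_0)-\arg u(\mathbf p,y_0)\pmod{2\pi}.$$
Since $Y$ is connected, $b$ does not depend on $y$. It is therefore a continuous cocycle over the **compact** space $F^2$. Bounding it on a finite symmetric generating set gives a constant $C$ with
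$$|b(g;\mathbf p)|\le C|g|\qquad(g\in G,\ \mathbf p\in F^2).\tag{3}$$

Suppose that $ay=y$. The element $a$ also fixes $F$ pointwise, so
$$b(a^n;\mathbf p)=n\,c(a;\mathbf p,y).$$
By (3) and distortion, $c(a;\mathbf p,y)=0$ for every $\mathbf p\in F^2$.

The point $v=j(y)$ is fixed by $f^k$ but not by $f$. Choose an isotopy from the identity to $f$ that fixes $q$, and let $(f_t)_{0\le t\le k}$ be its $k$-fold concatenation. The loop $f_t(v)-q$ lies in an open half-plane bounded by a line through $0$, so its winding number is zero.

Taking $\mathbf p=(p,q)$, we conclude that $f_t(v)-f_t(p)$ has winding number zero for every $p\in F$. This contradicts (F5), applied to $f|_{\mathbb D}$. ∎

## 6. Theorem A on the sphere

In this section, $\Gamma$ is a torsion-free finite-index subgroup of $\mathrm{Sp}_4(\mathbb Z)$ acting on $S^2$ by orientation-preserving homeomorphisms.

**Proposition 6.1.** *Every ergodic $\Gamma$-invariant probability measure is carried by a finite orbit.*

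*Proof.* Otherwise there is a non-atomic ergodic measure $\mu$. It is profinite by Corollary 3.3. By (F3),
$$\mu(\mathrm{Fix}(g))=0\qquad(g\ne1).\tag{4}$$

We will repeatedly use the following observation. Suppose that a finite-index subgroup of $\Gamma\cap J$ preserves an open set, and that $W$ is a component of this set with $\mu(W)>0$. Then $W$ has only finitely many translates, so its stabilizer has finite index. By Lemma 2.1(a), Lemma 4.1 applies on $W$. It gives measurable base points whose groups have finite index in $N$.

**Step 1: some nontrivial element of $\Gamma\cap Z$ has at least three fixed points.**

Let $1\ne z\in\Gamma\cap Z$. It has a fixed point by the Lefschetz theorem. The set $S^2\setminus\mathrm{Fix}(z)$ is invariant under $\Gamma\cap J$, and by (4) it has a component $W$ of positive measure.

Take a measurable base point $(N',\sigma,A,s)$ in $W$, and choose $k\geq1$ with $z^k\in N'$. The homeomorphism $\sigma(z^k)$ of the plane $\widetilde W$ preserves a nonzero finite measure. By (F4) it has a fixed point, so $z^k$ fixes a point of $W$. Thus $\mathrm{Fix}(z^k)\supsetneq\mathrm{Fix}(z)$. Applying this twice proves the claim.

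**Step 2: an invariant domain with a circle at infinity.**

Take $z$ as in Step 1, with at least three fixed points. Let $W$ be a component of $S^2\setminus\mathrm{Fix}(z)$ of positive measure.

If $S^2\setminus W$ has at least three components, then $\pi_1(W)$ is non-abelian, and we put $W_0=W$. Otherwise $S^2\setminus W$ has at most two components, and one of them, say $E$, has more than one point. We then put $W_0=S^2\setminus E$, which is a simply connected domain containing $W$.

In both cases $\mu(W_0)>0$, and a finite-index subgroup $H_0<\Gamma\cap J$ preserves $W_0$. Identify $\widetilde W_0$ with $\mathbb D$ as in (F6).

**Step 3: an action on the closed disc.**

Choose a measurable base point $(N_1,\sigma_1,A_1,s_1)$ in $W_0$, with $N_1<H_0\cap N$. By (F6), $\sigma_1$ extends to an action on $\overline{\mathbb D}$. Using Lemma 2.1(b), choose
$$1\ne\zeta\in[N_1,N_1]\subset Z,\qquad f=\sigma_1(\zeta).$$
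Then $f$ commutes with $\sigma_1(N_1)$.

The nilpotent group $N_1$ preserves a probability measure on $\partial\mathbb D$, so the boundary rotation number is a homomorphism on $N_1$. It vanishes on $\zeta$. Hence $f$ fixes a point of $\partial\mathbb D$.

**Step 4: a second, compatible base point.**

The set $W_0\setminus\mathrm{Fix}(\zeta)$ is $H_0$-invariant. By (4), it has a component $W_1$ with $\mu(W_1\cap A_1)>0$. Apply Lemma 4.1 on $W_1$ with $B=W_1\cap A_1$. We obtain a measurable base point $(N_2,\sigma_2,A_2,s_2)$ such that $A=A_1\cap A_2$ has positive measure. Replace $N_2$ by $N_1\cap N_2$, so that $N_2<N_1$ and $N_2$ preserves $A$.

Let $\mathcal L$ be the countable set of lifts $\widetilde W_1\to\widetilde W_0$ of the inclusion $W_1\subset W_0$. The group $N_2$ acts on $\mathcal L$ by
$$g\cdot j=\sigma_1(g)\,j\,\sigma_2(g)^{-1}.$$
For $x\in A$, let $j_x\in\mathcal L$ be the unique lift with $j_x(s_2(x))=s_1(x)$. Equivariance of the two sections gives $j_{gx}=g\cdot j_x$.

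The image of $\mu|_A$ under $x\mapsto j_x$ is thus a nonzero finite invariant measure on $\mathcal L$. Let $j$ be an atom. Its orbit is finite, so its stabilizer $N_3$ has finite index in $N_2$.

The map $j$ is $N_3$-equivariant. Its image contains no fixed point of $f$, because $W_1$ contains no fixed point of $\zeta$. So
$$j:\widetilde W_1\longrightarrow\mathbb D\setminus\mathrm{Fix}(f).$$

**Step 5: the contradiction.**

Choose $k\ge1$ with $a=\zeta^k\in N_3$. By Lemma 2.1(b), $a$ is distorted in $N_3$. Lemma 5.1, with $G=N_3$ and $Y=\widetilde W_1$, shows that $\sigma_2(a)$ has no fixed point.

But $\sigma_2(a)$ is an orientation-preserving homeomorphism of the plane $\widetilde W_1$, and it preserves the nonzero finite measure $(s_2)_*(\mu|_{A_2})$. This contradicts (F4). ∎

**Corollary 6.2.** *A finite-index subgroup of $\Gamma$ fixes pointwise the support of every $\Gamma$-invariant probability measure on $S^2$.*

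*Proof.* Let $\mathrm{Per}$ be the set of points with finite $\Gamma$-orbit. By Proposition 6.1 and ergodic decomposition, every invariant probability measure is carried by $\mathrm{Per}$. It suffices to find a finite-index subgroup that fixes $\mathrm{Per}$ pointwise.

This is clear if $\mathrm{Per}$ has at most two points. Otherwise choose three points of $\mathrm{Per}$, and let $\Gamma'$ be their pointwise stabilizer.

Let $F$ be any finite $\Gamma$-invariant set containing these three points. By (F3), each $g\in\Gamma'$ has finite order in the mapping class group of $(S^2,F)$. By Nielsen realization, its class contains a finite-order homeomorphism, which is conjugate to a rotation. That homeomorphism fixes three points, so it is the identity. Hence $g$ fixes $F$ pointwise. Such sets $F$ cover $\mathrm{Per}$. ∎

## 7. Other surfaces and other lattices

**Lemma 7.1.** *Let a Kazhdan group $\Gamma$ act on a closed orientable surface $\Sigma$ of positive genus by homeomorphisms isotopic to the identity, preserving some probability measure. Then a finite-index subgroup $\Gamma'$ has a lifted action on the plane $\widetilde\Sigma$ with the following property. For every ergodic $\Gamma'$-invariant probability measure $\mu$, there is a $\mu$-measurable equivariant section $\Sigma\to\widetilde\Sigma$.*

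*Proof.* Identify $\widetilde\Sigma$ with $\mathbb H^2$ or $\mathbb R^2$, so that the deck group $\Pi$ lies in $\mathrm{PSL}_2(\mathbb R)$ or equals $\mathbb Z^2$.

In genus at least two, every element has a unique lift commuting with $\Pi$. We use these lifts and take $\Gamma'=\Gamma$.

On the torus all lifts commute with $\Pi$. Fix one invariant probability measure. The mean displacement with respect to it is a homomorphism from the group of all lifts to $\mathbb R^2$, and it restricts to the inclusion on $\mathbb Z^2$. The induced homomorphism $\Gamma\to\mathbb R^2/\mathbb Z^2$ has finite image by property (T). Let $\Gamma'$ be its kernel, and use the lifts with mean displacement zero.

Now let $\mu$ be ergodic for $\Gamma'$. Choose a Borel section $s_0$ and write
$$\tilde g\,s_0(x)=w(g,x)\,s_0(gx),\qquad w(g,x)\in\Pi.$$
Since the lifts commute with $\Pi$, the map $w^{-1}$ is a cocycle. Compact subgroups of $\mathrm{PSL}_2(\mathbb R)$, and of the translation group $\mathbb R^2$, fix a point of $\widetilde\Sigma$. So (F1) gives a measurable map $\varphi:\Sigma\to\widetilde\Sigma$ with
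$$\varphi(gx)=w(g,x)^{-1}\varphi(x).$$

Define $\psi(d\,s_0(x))=d\,\varphi(x)$ for $d\in\Pi$. The map $\psi:\widetilde\Sigma\to\widetilde\Sigma$ is $\Pi$-equivariant and $\Gamma'$-invariant. Choose a Borel set meeting every $\Pi$-orbit exactly once. Its preimage under $\psi$ is the image of the required section. ∎

**Proof of Theorem B.** The case of the sphere is Proposition 3.2. In positive genus, take $\Gamma'$ from Lemma 7.1. An ergodic $\Gamma$-invariant probability measure has finitely many $\Gamma'$-ergodic components. Each is isomorphic to an invariant measure for the lifted action on the sphere $\widetilde\Sigma\cup\{\infty\}$, so each has discrete spectrum. Finally, the $\Gamma$-translates of a finite-dimensional $\Gamma'$-invariant subspace span a finite-dimensional space. ∎

**Proof of Theorem A.** First let $\Gamma$ have finite index in $\mathrm{Sp}_4(\mathbb Z)$. We may assume that an invariant probability measure exists, and we may pass freely to finite-index subgroups.

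If the surface has boundary, pass to its double. If it is non-orientable, pass to its orientation cover. The action and its invariant measures extend or lift in each case. By (F3), we may therefore assume that $\Gamma$ is torsion-free and acts on a closed orientable surface $\Sigma$ by homeomorphisms isotopic to the identity.

For $\Sigma=S^2$, apply Corollary 6.2. Otherwise apply it to the action of $\Gamma'$ on $\widetilde\Sigma\cup\{\infty\}$ given by Lemma 7.1. This yields a finite-index subgroup $\Gamma''<\Gamma'$. Every ergodic $\Gamma'$-invariant probability measure on $\Sigma$ lifts to an invariant probability measure on $\widetilde\Sigma$, so it is carried by the closed set $\mathrm{Fix}(\Gamma'')\subset\Sigma$. By ergodic decomposition, this set contains the support of every $\Gamma$-invariant probability measure.

Now let $\Gamma$ be any of the lattices in the theorem. It contains a copy $\Gamma_0$ of a finite-index subgroup of $\mathrm{Sp}_4(\mathbb Z)$; for the two named families, use the block embeddings. Let $S$ be the union of the supports of the $\Gamma$-invariant probability measures. The set $S$ is $\Gamma$-invariant, so its pointwise stabilizer is normal. By the case just proved, this stabilizer contains a finite-index subgroup of $\Gamma_0$. It is therefore infinite, and it has finite index in $\Gamma$ by (F3). ∎
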